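\documentclass[11pt]{article}
\usepackage[top=2cm,bottom=2cm,left=2cm,right=2cm]{geometry}
\usepackage{palatino}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\Sph}{{\mathbf S}}
\newcommand{\Sch}{{\mathcal S}}
\newcommand{\A}{{\mathcal A}}
\newcommand{\U}{{\mathcal U}}
\newcommand{\g}{{\mathfrak g}}
\newcommand{\eps}{\varepsilon}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\IM}{Im}
\numberwithin{equation}{section}

\title{Approximate controllability of the Gross--Pitaevskii equation\\ by a uniform field}
\author{Claude}
\date{Autonomous unpublished manuscript}

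\begin{document}
\maketitle

\begin{abstract}
We study the defocusing cubic Schr\"odinger equation on $\R^3$, in a trap, driven by a spatially uniform field. Such a control amounts to displacing the trap. We show that the system is globally $H^1$-approximately controllable, for data of any size, when the trap behaves at infinity like a positive, even, homogeneous function of degree $\alpha\in(0,2)$. The conclusion fails for constant, harmonic and short range potentials, and the control time cannot be bounded.

Known global results for nonlinear Schr\"odinger equations with bilinear controls act so fast that the nonlinearity is negligible. This is impossible here, and we use nonlinear scattering instead. A rapidly moving trap acts as a lens, which sends back a dilated copy of the outgoing wave, and on large copies the dynamics is almost linear.
\end{abstract}

\section{Introduction}

\subsection{Model}

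Let $\lambda>0$. We are interested in the Gross--Pitaevskii equation with dipolar control,
\begin{equation}\label{GP}
\begin{cases}
\left(i\partial_t+\frac12\Delta-V\right)\psi=\lambda|\psi|^2\psi+\big(u(t)\cdot x\big)\psi, & (t,x)\in(0,T)\times\R^3,\\
\psi(0,\cdot)=\psi_0.
\end{cases}
\end{equation}
The control $u:(0,T)\to\R^3$ is piecewise constant. The trap $V$ is \emph{at most quadratic}:
\begin{equation}\label{quad}
V\in C^\infty(\R^3,\R),\qquad \partial^\gamma V\in L^\infty(\R^3)\quad\text{for all }|\gamma|\ge2 .
\end{equation}
We write $\|\cdot\|_p$ for the norm of $L^p(\R^3)$, $\jb{x}=(1+|x|^2)^{1/2}$, and
\[
\Sigma:=\{f\in L^2(\R^3,\C)\,;\ \|f\|_\Sigma:=\|\nabla f\|_2+\|\jb{x}f\|_2<\infty\},\qquad
\Sph:=\{f\in\Sigma\,;\ \|f\|_2=1\}.
\]
Since $\lambda$ is arbitrary, normalizing the mass is no restriction. For $\psi_0\in\Sph$, system \eqref{GP} has a unique solution $\psi(\cdot\,;u,\psi_0)\in C^0([0,T],\Sph)$. In an accelerated frame, the control term disappears and $V$ becomes $V(\cdot+q(t))$, with $\ddot q=-u$. Thus \eqref{GP} describes a Bose--Einstein condensate in a trap of fixed shape, of which one only chooses the position.

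\subsection{Bibliographical comments about bilinear control}

\subsubsection{Exact controllability}

Regular control potentials prevent exact controllability, by the argument of Ball, Marsden and Slemrod \cite{BMS}; see \cite{CT} for the Gross--Pitaevskii equation. The positive results that we know concern bounded one-dimensional domains or radial reductions. They include the linear equation in a moving box \cite{BC}, local results for nonlinear equations \cite{BL}, and recent global results on the circle, with potentials of limited regularity \cite{BDR,N2}.

\subsubsection{Approximate controllability in large time}

\begin{definition}
Let $\mathcal H=L^2$ or $H^1$. System \eqref{GP} is \textbf{$\mathcal H$-approximately controllable} if, given $\psi_0,\psi_1\in\Sph$ and $\eps>0$, one can find $T>0$, $\theta\in\R$ and a piecewise constant control $u$ with $\|\psi(T;u,\psi_0)-e^{i\theta}\psi_1\|_{\mathcal H}<\eps$.
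\end{definition}

For linear equations with discrete spectrum, approximate controllability follows from Galerkin methods \cite{CMSB} or Lyapunov methods \cite{N10}, and it is generic with respect to the potential \cite{MS}. These proofs use that the flows are isometries, so that errors are not amplified over long times. Nonlinear flows do not have this property.

\subsubsection{Obstructions}

A uniform field does not control the harmonic oscillator \cite{MR}. For linear equations with an at most quadratic trap, it does not give small-time controllability \cite{BCT}. Beauchard, Carles and Pozzoli \cite{BCP} proved both obstructions for the logarithmic nonlinearity. They left open whether a uniform field controls the nonlinear equation in large time when the trap is not quadratic \cite[Section~1.3]{BCP}.

\subsubsection{Small-time approximate controllability}

With other control potentials, one can act in arbitrarily small time. Phases were controlled in \cite{DN,DP}, and whole states of linear equations in \cite{BP1,BP2}. The first global result for a nonlinear equation is that of \cite{BCP}. It concerns the logarithmic nonlinearity, whose flow is Lipschitz on $L^2$ uniformly in the control, and on $\R^d$ it requires a Gaussian control potential in addition to the uniform field. Power nonlinearities on $\T^d$, with trigonometric control potentials, have since been treated between nowhere vanishing states in \cite{N1}; see also \cite{BDR}. In all these works, the control acts before the nonlinear term has any effect.

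\subsubsection{Background on the Gross--Pitaevskii equation}

Displacing an anharmonic trap is an experimental way to prepare excited states of a condensate \cite{Bucker}. Two other experimental techniques inspired our proof: a rapidly moving trap creates a time-averaged potential \cite{TOP,paint}, and harmonic pulses act as lenses which magnify a matter wave \cite{Asteria}. On the mathematical side, solutions without potential scatter in $\Sigma$ \cite{GV}. Carles \cite{Ca03} and Carles and Miller \cite{CM} showed that, for quadratic potentials in a semiclassical regime, the scattering operator describes the crossing of a point focus.

\subsection{Main results}

\begin{definition}\label{def:trap}
Let $\alpha\in(0,2)$. A function $V$ satisfying \eqref{quad} is a \textbf{trap of degree $\alpha$} if $V=V_0+V_1$, where $V_1\in L^\infty(\R^3)$, $V_0\in C^2(\R^3)$,
\[
|\partial^\gamma V_0(x)|\le C\jb{x}^{\alpha-|\gamma|}\ \text{ for }|\gamma|\le2,\qquad
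V_0(x)=V_\infty(x)+o(|x|^\alpha)\ \text{ as }|x|\to\infty,
\]
and $V_\infty$ is even, homogeneous of degree $\alpha$, smooth and positive on $\R^3\setminus\{0\}$.
\end{definition}

Examples are $(1+x\cdot Ax)^{\alpha/2}+V_1(x)$, where $A$ is positive definite and $V_1$ is bounded together with all its derivatives. They include the smoothed quadrupole trap $(1+x_1^2+x_2^2+4x_3^2)^{1/2}$. The shape of $V$ on any given ball is arbitrary.

\begin{theorem}\label{Thm:main}
Let $\lambda>0$, $\alpha\in(0,2)$, and let $V$ be a trap of degree $\alpha$. Then system \eqref{GP} is $H^1$-approximately controllable.
\end{theorem}

There is no smallness or genericity assumption, and the states may vanish or carry vortices. We know of no earlier global controllability result for a nonlinear Schr\"odinger equation on $\R^d$ driven by a uniform field alone. The next statement shows that large times are necessary, and that the assumptions on the growth of $V$ cannot be dropped.

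\begin{theorem}\label{Thm:neg}
Let $\lambda>0$ and let $V$ satisfy \eqref{quad}.
\begin{enumerate}
\item For all $\psi_0\in\Sph$ and $T>0$, the states reached from $\psi_0$ in time at most $T$ form a nowhere dense subset of $(\Sph,\|\cdot\|_2)$.
\item If $V$ is the sum of a constant and a nonnegative quadratic form, then \eqref{GP} is not $L^2$-approximately controllable.
\item If $\nabla V\in L^\infty$ and $V\in L^p$ for some $p\in[2,3)$, then \eqref{GP} is not $L^2$-approximately controllable.
\end{enumerate}
\end{theorem}

In particular, for $V=\jb{x}^\alpha$ with $\alpha\in[0,2]$, the system is approximately controllable if and only if $0<\alpha<2$. Statement~3 applies to Gaussian wells of any depth.

Theorem~\ref{Thm:main} answers the question of \cite{BCP} for the cubic nonlinearity and the above class of traps. It does not settle it for the logarithmic equation, whose solutions do not scatter. The cubic equation in dimensions one and two, and anharmonic traps of quadratic growth, are not covered either.

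\subsection{Proof strategy}

Let $V$ be a trap of degree $\alpha$. We set
\[
\beta:=\max(\alpha-1,0)\in[0,1),\qquad \|f\|_X:=\|\nabla f\|_2+\|\jb{x}^\beta f\|_2 .
\]
As $V_1$ and $D^2V_1$ are bounded, so is $\nabla V_1$, and therefore $|\nabla V|\le C\jb{x}^\beta$. Fix $\psi_0\in\Sph$, and let
\[
K:=\text{the closure in }(\Sph,\|\cdot\|_X)\text{ of the set of all }e^{i\theta}\psi(T;u,\psi_0),\quad T\ge0,\ \theta\in\R .
\]
We shall prove that $K=\Sph$.

Moving the trap rapidly replaces $V$ by an average of its translates. Averaging over a region of size $R\gg1$ produces an almost harmonic potential, of frequency $\omega\sim R^{\alpha/2-1}\ll1$. In this weak potential, the solution first scatters, then evolves linearly for a time of order $1/\omega$, and finally refocuses. Let $\Omega_\pm$ be the wave operators of the equation without potential (Proposition~\ref{Prop:scatt}), and let
\[
D_\ell f(x):=|\ell|^{-3/2}f(x/\ell),\qquad \ell\in\R\setminus\{0\}.
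\]
Two successive lenses give the following result.

\begin{theorem}\label{Thm:dil}
If $f\in\Sph$ and $\Omega_+f\in K$, then $\Omega_-D_{-\ell}f\in K$ for every $\ell>0$.
\end{theorem}

The nonlinear evolution of the initial and final states is entirely contained in $\Omega_\pm$. At scale $\ell\gg1$, the coupling constant becomes $\lambda/\ell$, while the trap becomes strong. We may thus dilate the asymptotic state, act on it linearly, and contract it again. (Dilations were used in \cite{BP1} for another purpose, namely to shorten the time in a linear equation.) We conclude with a linear criterion, in which $H_W:=-\frac12\Delta+W$.

\begin{theorem}\label{Thm:lin}
Let $\A\subset\Sph$ be nonempty and closed in $\Sigma$. Assume that $e^{-itH_W}\A\subset\A$ whenever $t\ge0$ and $W=V_\infty*m+L$, with $0\le m\in C_c^\infty(\R^3)$ and $L$ real affine. Then $\A=\Sph$.
\end{theorem}

\subsection{Structure of the article}

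Section~\ref{sec:WP} collects the facts we need about the Cauchy problem. In Section~\ref{sec:real}, we construct the averaged potentials and the lenses. Theorem~\ref{Thm:dil} is proved in Section~\ref{sec:dil}, Theorems~\ref{Thm:lin} and~\ref{Thm:main} in Section~\ref{sec:lin}, and Theorem~\ref{Thm:neg} in Section~\ref{sec:neg}. The appendix contains the proof of a stability lemma. We denote the Schwartz space by $\Sch$.

\section{The Cauchy problem}\label{sec:WP}

\subsection{Well-posedness}

By a \emph{potential} we mean a real function $U(t,x)$, piecewise $C^1$ in $t$, such that $U$ and $\partial_tU$ are at most quadratic in $x$, locally uniformly in $t$. A family of potentials is \emph{bounded} if $U(t,0)$, $\nabla U(t,0)$ and each $\partial^\gamma U$, $|\gamma|\ge2$, are uniformly bounded on the time interval considered. For $\lambda\ge0$, the equation
\begin{equation}\label{NLS}
i\partial_t\psi+\tfrac12\Delta\psi=U\psi+\lambda|\psi|^2\psi
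\end{equation}
is globally well-posed in $\Sigma$, conserves the $L^2$ norm, and propagates $\Sch$ regularity \cite{Ca11,CS}. When $U$ does not depend on time, we denote the flow by $\Phi^t_{U,\lambda}$. Set $e(\psi):=(\|\nabla\psi\|_2^2+\lambda\|\psi\|_4^4)^{1/2}$. The energy identity and the continuity equation give, for every Lipschitz weight $w$,
\begin{equation}\label{apriori}
\Big|\frac{d}{dt}e(\psi)\Big|\le\|\psi\nabla U\|_2,\qquad
\Big|\frac{d}{dt}\|w\psi\|_2\Big|\le\|\nabla w\|_\infty\|\nabla\psi\|_2 .
\end{equation}

\subsection{Stability}

On a time interval $I$, we use the spaces
\[
S:=L^\infty_tL^2_x\cap L^2_tL^6_x,\qquad S':=L^1_tL^2_x+L^2_tL^{6/5}_x,\qquad Z:=L^4_tL^6_x .
\]
H\"older and Sobolev inequalities yield
\begin{equation}\label{holder}
\|f_1f_2f_3\|_{S'}\le\|f_1\|_Z\|f_2\|_Z\|f_3\|_{L^\infty L^2},\qquad
\|f\|_Z^2\le C\|f\|_{L^2L^6}\|\nabla f\|_{L^\infty L^2}.
\end{equation}
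Given $\omega\in(0,1]$ and $b\in[0,1]$, put $w:=\jb{\omega x}^b$ and
\[
\|f\|_w:=\|\nabla f\|_2+\|wf\|_2,\qquad \|f\|_{S_w}:=\|\nabla f\|_S+\|wf\|_S,\qquad \|f\|_{S'_w}:=\|\nabla f\|_{S'}+\|wf\|_{S'} .
\]
For $\omega=1$, the choices $b=1$ and $b=\beta$ give the norms of $\Sigma$ and $X$. We need estimates which are uniform in $\omega$, under the conditions
\begin{equation}\label{H}
\omega|I|\le M,\qquad 0\le\lambda\le M,\qquad |\nabla U|\le M\omega w,\qquad |\partial^\gamma U|\le M_\gamma\omega^{|\gamma|}\ \text{ for }|\gamma|\ge2 .
\end{equation}
We say that $\phi$ solves \eqref{NLS} \emph{with source $G$} if $G$ is added to the right hand side.

\begin{lemma}\label{lem:stab}
Assume \eqref{H}, with $I$ compact, and let $t_0\in I$. Let $\psi\in C^0(I,\Sigma)$ solve \eqref{NLS}, and let $\phi\in C^0(I,\Sigma)$ solve \eqref{NLS} with source $G$. There are $C,\delta_0>0$, depending only on $M$ and $(M_\gamma)$, such that:
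\begin{enumerate}
\item $e(\psi(t))+\|w\psi(t)\|_2\le C\big(e(\psi(t_0))+\|w\psi(t_0)\|_2\big)$ for all $t\in I$.
\item If $\|\psi\|_Z+\|\phi\|_Z\le M$, then $\|\psi-\phi\|_S\le C\big(\|(\psi-\phi)(t_0)\|_2+\|G\|_{S'}\big)$.
\item If $\|\phi\|_Z+\sup_I\|\phi\|_w\le M$ and $\delta:=\|(\psi-\phi)(t_0)\|_w+\|G\|_{S'_w}\le\delta_0$, then
$\|\psi-\phi\|_{S_w}+\|\psi-\phi\|_Z\le C\delta$.
\end{enumerate}
\end{lemma}

This is a variant of the usual long time perturbation lemma (see e.g.\ \cite{TVZ}); it is proved in Appendix~\ref{app}. We deduce that the flow is continuous with respect to weak convergence of the potential.

\begin{lemma}\label{lem:cont}
Let $(U_n)$ be a bounded family of potentials on a compact interval $I\ni0$, and let $U$ be a potential such that $\Theta_n(t,x):=\int_0^t(U_n-U)(s,x)\,ds\to0$ for all $(t,x)$. Let $0\le\lambda_n\to\lambda$ and $f_n\to f$ in $\Sigma$. Then the solution $\psi_n$ of \eqref{NLS} associated with $(U_n,\lambda_n,f_n)$ converges in $C^0(I,\Sigma)$ to the solution $\psi$ associated with $(U,\lambda,f)$.
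\end{lemma}

\begin{proof}
We use Lemma~\ref{lem:stab} with $\omega=b=1$. Let $\eta>0$ be small, and let $\phi$ solve \eqref{NLS} for $(U,\lambda)$, with $\phi(0)\in\Sch$ and $\|\phi(0)-f\|_\Sigma\le\eta$. Then $\|\phi-\psi\|_{L^\infty\Sigma}\le C\eta$. The function $\phi_n:=e^{-i\Theta_n}\phi$ solves \eqref{NLS} for $(U_n,\lambda_n)$, with source
\[
G_n=\tfrac12[\Delta,e^{-i\Theta_n}]\phi+(\lambda-\lambda_n)e^{-i\Theta_n}|\phi|^2\phi .
\]
Each $x$-derivative of $\Theta_n$ is $O(\jb{x}^2)$ uniformly in $n$, and tends to $0$ locally uniformly, by Ascoli's theorem. As $\phi\in C^0(I,\Sch)$, we get $G_n\to0$ in $L^1\Sigma$ and $\phi_n\to\phi$ in $L^\infty\Sigma$. Hence $\limsup\|\psi_n-\phi\|_{L^\infty\Sigma}\le C\eta$, with $C$ independent of $\eta$.
\end{proof}

\subsection{Scattering}

\begin{proposition}\label{Prop:scatt}
Let $U=0$ and $\lambda\ge0$.
\begin{enumerate}
\item For every solution $\phi\in C^0(\R,\Sigma)$ of \eqref{NLS}, the limits $f_\pm=\lim_{t\to\pm\infty}e^{-it\Delta/2}\phi(t)$ exist in $\Sigma$. The maps $\Omega^\lambda_\pm:f_\pm\mapsto\phi(0)$ are well-defined homeomorphisms of $\Sigma$. They preserve the $L^2$ norm and commute with constant phases.
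\item The quantity $\|\phi\|_{Z(\R)}+\sup_t\|\phi(t)\|_{H^1}$ is bounded in terms of $\lambda$ and $\|\phi(0)\|_\Sigma$.
\item If $\lambda\|f\|_\Sigma^2$ is small, then $\|\Omega_\pm^\lambda f-f\|_\Sigma+\|(\Omega_\pm^\lambda)^{-1}f-f\|_\Sigma\le C\lambda\|f\|_\Sigma^3$.
\end{enumerate}
\end{proposition}

Statement~1 is the classical scattering theory in $\Sigma$, see \cite{GV} and \cite[Chapter~7]{Caz}. The pseudo-conformal law gives $\|(x+it\nabla)\phi(t)\|_2\le\|x\phi(0)\|_2$. With the conservation of energy, this implies $\|\phi(t)\|_6\le C\jb{t}^{-1}$, hence Statement~2. Statement~3 is the small data theory. Indeed, by Strichartz estimates and \eqref{holder}, the sum $y$ of the $S$ norms of $\phi$, $\nabla\phi$ and $(x+it\nabla)\phi$ satisfies $y\le C\|f\|_\Sigma+C\lambda y^3$, whether $f$ is prescribed at $t=0$ or at $t=\pm\infty$, and the Duhamel term is bounded by $C\lambda y^3$.

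We omit the index $\lambda$ when it is the constant of \eqref{GP}. By scaling, for $\ell>0$,
\begin{equation}\label{scaling}
\Phi^{\ell^2t}_{U,\lambda}D_\ell=D_\ell\,\Phi^t_{\ell^2U(\ell\,\cdot),\lambda/\ell},\qquad
\Omega_\pm^\lambda D_\ell=D_\ell\,\Omega_\pm^{\lambda/\ell}.
\end{equation}

\subsection{Representation formula in a moving frame}

The following change of unknown is classical, see e.g.\ \cite{BCT,BCP}. Let $q:[0,T]\to\R^3$ be $C^1$ and piecewise $C^3$, with $q(0)=\dot q(0)=0$. Set $\vartheta(t):=-\int_0^t\big(\frac12|\dot q|^2+(u+\ddot q)\cdot q\big)$. A direct computation shows that
\begin{equation}\label{frame}
\psi(t;u,\psi_0)(x)=e^{i\dot q(t)\cdot x+i\vartheta(t)}\,\Psi(t,x-q(t)),
\end{equation}
where $\Psi(0)=\psi_0$ and $\Psi$ solves \eqref{NLS} with
\begin{equation}\label{frameU}
U(t,x)=V(x+q(t))+\big(u(t)+\ddot q(t)\big)\cdot x .
\end{equation}

\section{Realizable potentials}\label{sec:real}

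In Sections~\ref{sec:real} to~\ref{sec:lin}, $V$ is a trap of degree $\alpha$. By Lemma~\ref{lem:stab} with $\omega=1$ and $b=\beta$, each map $\psi(T;u,\cdot)$ is continuous on $(\Sph,\|\cdot\|_X)$. It therefore sends $K$ into $K$. Note that $K$ is also closed in $\Sigma$, and invariant under constant phases.

\begin{definition}
A time-independent potential $U$ is \textbf{realizable} if $\Phi^t_{U,\lambda}K\subset K$ for all $t\ge0$.
\end{definition}

By Lemma~\ref{lem:cont}, the pointwise limit of a bounded sequence of realizable potentials is realizable.

\subsection{A key ingredient}

For a smooth function $W$, we write $W^\flat(x):=W(x)-W(0)-\nabla W(0)\cdot x$. For $m\in C_c^\infty(\R^3,\R)$ and $R\ge1$, we set
\[
m^R:=R^{-3}m(\cdot/R),\qquad W_R[m](x):=R^{-\alpha}(V*m^R)(Rx).
\]

\begin{lemma}\label{lem:blow}
The family $(W_R[m])_{R\ge1}$ is bounded. As $R\to\infty$, it converges to $V_\infty*m$, locally uniformly with all derivatives.
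\end{lemma}

\begin{proof}
We have $W_R[m]=\big(R^{-\alpha}V(R\,\cdot)\big)*m$, and $R^{-\alpha}V(R\,\cdot)\to V_\infty$ locally uniformly. This gives the convergence. The function $R^{-\alpha}V_1(R\,\cdot)$ is uniformly bounded. The Hessian of $R^{-\alpha}V_0(R\,\cdot)$ is bounded by $C|x|^{\alpha-2}$, whose integrals over unit balls are uniformly bounded. Putting the remaining derivatives on $m$ gives the bounds.
\end{proof}

\begin{proposition}\label{Prop:real}
If $0\le m\in C_c^\infty(\R^3)$, $\int m\le1$ and $L$ is real affine, then $V*m+L$ is realizable.
\end{proposition}

\begin{proof}
A constant only changes the global phase, so we may assume $L(x)=p\cdot x$.

\medskip\noindent\emph{Step 1: The case $\int m=1$.} Fix $T>0$. Let $\nu_n$ be finitely supported probability measures, carried by a fixed ball $B$ centered at $0$, which converge weakly to $m\,dx$. Two points of $B$ can be joined in any positive time, from rest to rest, by a piecewise constant acceleration along a segment. Hence there is a $C^1$, piecewise quadratic path $q_n:[0,T]\to B$, at rest at the origin at times $0$ and $T$, with the following property. In each interval $[jT/n,(j+1)T/n]$, it stays at $-y$ during a time at least $(1-\frac1n)\frac Tn\nu_n(\{y\})$, for every atom $y$ of $\nu_n$.

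Apply the piecewise constant control $u_n=p-\ddot q_n$ to a state $f\in K$. By \eqref{frame}, the solution of \eqref{NLS} with datum $f$ and potential $U_n(t,x)=V(x+q_n(t))+p\cdot x$ belongs to $K$ at time $T$. The family $(U_n)$ is bounded, and $\int_0^tU_n(s,x)\,ds\to t\,(V*m+L)(x)$. Lemma~\ref{lem:cont} gives $\Phi^T_{V*m+L,\lambda}f\in K$.

\medskip\noindent\emph{Step 2: The general case.} Let $m_0\in C_c^\infty$ be a probability density. By Step~1, the potential
\[
V*m+L+\Big(1-\int m\Big)(V*m_0^R)^\flat
\]
is realizable. Now $(V*m_0^R)^\flat=R^\alpha W_R[m_0]^\flat(\cdot/R)$. By Lemma~\ref{lem:blow} and $\alpha<2$, this is a bounded family which tends to $0$ as $R\to\infty$.
\end{proof}

\subsection{Lenses}

An average of $V$ at scale $R$ is nearly quadratic for $|x|\ll R$. However, we shall use it for a long time, and several further Taylor coefficients must vanish. We fix
\begin{equation}\label{k}
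k:=3\ \text{ if }\alpha\ge1,\qquad k:=\text{an integer larger than }2/\alpha\ \text{ if }\alpha<1 .
\end{equation}
In both cases $k\ge3$ and $k\alpha>2$.

The Fourier transform $\widehat V_\infty$ is smooth on $\R^3\setminus\{0\}$ \cite[Theorem~7.1.18]{Hor}. It is real and even. It does not vanish identically there, because $V_\infty$ is not a polynomial. We fix an open ball
\begin{equation}\label{O}
\mathcal O\subset\R^3\setminus\{0\}\quad\text{on which }\widehat V_\infty\text{ does not vanish}.
\end{equation}

For a smooth function $W$, let $J(W):=(\partial^\gamma W(0))_{2\le|\gamma|\le k}$. We write this jet as a pair, made of the Hessian and of the higher derivatives. Consider the convex cone
\[
\mathcal J:=\{J(V_\infty*m)\,;\ 0\le m\in C_c^\infty(\R^3)\}.
\]

\begin{lemma}\label{lem:jets}
The interior of $\mathcal J$ contains a point $(B,0)$ with $B$ positive definite.
\end{lemma}

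\begin{proof}
\emph{Step 1: The dual cone.} A nonzero linear form on jets is a differential operator $P=P_2+\dots+P_j$ with constant coefficients, where $P_i$ is homogeneous of order $i$, $P_j\ne0$ and $j\le k$. Assume that it is nonnegative on $\mathcal J$, that is, $PV_\infty\ge0$ in the sense of distributions. Each $P_iV_\infty$ is homogeneous of degree $\alpha-i$. Concentrating the test function at the origin, we find that $\mu:=P_jV_\infty$ is a nonnegative measure. By \eqref{O}, $\mu\ne0$.

The measure $\mu$ has the parity of $j$, so $j$ is even. The mass of the ball of radius $r$ centered at $0$ is $cr^{3+\alpha-j}$ with $c>0$, so $j\le3+\alpha$. In view of \eqref{k}, we conclude that $j=2$. The fact that $\mu\neq0$ also shows that no nonzero linear form vanishes on $\mathcal J$. Hence $\mathcal J$ has nonempty interior.

\medskip\noindent\emph{Step 2: Separation.} If the lemma is false, some nonzero linear form is nonnegative on $\mathcal J$ and nonpositive at all points $(B,0)$, $B>0$. By Step~1, it reads $P=-\sum a_{ij}\partial_i\partial_j$, where the symmetric matrix $a$ is nonzero and nonnegative. Take $W=V_\infty*m$, with $m\ge0$ and $m\ne0$. Then $\sum a_{ij}\partial_i\partial_jW\le0$. After a linear change of variables, the restriction of $W$ to the range of $a$ is superharmonic. It tends to $+\infty$ at infinity, which contradicts the strong minimum principle.
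\end{proof}

The matrices $B$ given by Lemma~\ref{lem:jets} contain an open cone. The directions of triples of odd positive integers are dense in the positive octant. After a rotation, which preserves our assumptions, we may therefore take $B=D^2Q$, where
\begin{equation}\label{Q}
Q(x):=\tfrac12\sum_{j=1}^3n_j^2x_j^2,\qquad n_1,n_2,n_3\text{ odd and positive},\qquad\gcd(n_1,n_2,n_3)=1 .
\end{equation}

\begin{proposition}\label{Prop:lens}
There is $c>0$ such that, for every large $R$ and $\omega:=cR^{\alpha/2-1}$, there is a potential $U_R=\omega^2Q+r_R$ with the following properties: $a^2U_R$ is realizable for all $a\in(0,1]$, and
\begin{equation}\label{lens}
|\partial^\gamma U_R|\le C_\gamma\omega^{|\gamma|}\ \text{ for }|\gamma|\ge2,\qquad
|\partial^\gamma r_R(x)|\le CR^{\alpha-k-1}|x|^{k+1-|\gamma|}\ \text{ for }|\gamma|\le1,
\end{equation}
with constants independent of $R$.
\end{proposition}

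\begin{proof}
Since $J(Q)$ is interior to $\mathcal J$, there are nonnegative $m_1,\dots,m_n\in C_c^\infty$ whose jets $J(V_\infty*m_i)$ form a basis in which $J(Q)$ has positive coordinates. By Lemma~\ref{lem:blow}, for large $R$, the jets $J(W_R[m_i])$ also form a basis, and the coordinates $c_i(R)$ of $J(Q)$ in it are positive and bounded. Choose $c$ such that $c^2\sum_ic_i(R)\int m_i\le1$ for all large $R$, and set
\[
U_R(x):=c^2\sum_ic_i(R)\,(V*m_i^R)^\flat(x)=c^2R^\alpha\sum_ic_i(R)\,W_R[m_i]^\flat(x/R).
\]
Proposition~\ref{Prop:real} applies to $a^2U_R$. The Taylor polynomial of order $k$ of $U_R$ at $0$ is $\omega^2Q$. For $|\gamma|\ge2$, Lemma~\ref{lem:blow} gives $|\partial^\gamma U_R|\le C_\gamma R^{\alpha-|\gamma|}$, and $R^{\alpha-|\gamma|}\le R^{(\alpha/2-1)|\gamma|}$. Taylor's formula yields the bound on $r_R$.
\end{proof}

\section{Dilations of asymptotic states}\label{sec:dil}

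This section is devoted to Theorem~\ref{Thm:dil}. Fix $\ell>0$, and $a_1,a_2\in(0,1]$ with $a_1/a_2=\ell$. For large $R$, define
\[
T_1:=\frac{\pi}{2a_1\omega},\qquad T:=T_1+\frac{\pi}{2a_2\omega},\qquad
a(t):=\begin{cases}a_1&\text{on }[0,T_1],\\ a_2&\text{on }(T_1,T],\end{cases}
\]
and
\[
U(t,x):=a(t)^2U_R(x),\qquad \widetilde U(t,x):=a(t)^2\omega^2Q(x),\qquad w:=\jb{\omega x}.
\]
Both $U$ and $\widetilde U$ satisfy \eqref{H} on $[0,T]$, with $b=1$ and constants independent of $R$.

\subsection{The linear harmonic flow}

Let $\U(t)$ be the propagator of \eqref{NLS} from time $0$ to time $t$, for the potential $\widetilde U$ and $\lambda=0$. The operators introduced in the next proof are those of \cite{Ca03,CM}.

\begin{lemma}\label{lem:harm}
\begin{enumerate}
\item $\U(T)=\kappa D_{-\ell}$, where $\kappa\in\C$ has modulus one and does not depend on $R$.
\item For $f\in\Sch$ and all $\gamma,\gamma'$, the norm $\|(\omega x)^\gamma\partial^{\gamma'}\U(t)f\|_2$ is bounded uniformly in $R$ and $t\in[0,T]$.
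\item There is $C$ such that, for $f\in\Sigma$, $\tau\ge0$ and $R$ large (depending on $\tau$),
\[
\|\U(\cdot)f\|_{Z([\tau,T-\tau])}\le C\big(\jb{\tau}^{-3/4}+\omega^{1/3}\big)\|f\|_\Sigma .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The variables separate. In one dimension, the propagator of the oscillator of frequency $\nu$ at time $n\pi/(2\nu)$ is $e^{-in\pi/4}D_{\nu^{-1/2}}\mathcal F^nD_{\nu^{1/2}}$. Here $\mathcal F$ is the unitary Fourier transform, and the dilations are one-dimensional. For odd $n$, we have $\mathcal F^nD_\mu=D_{1/\mu}\mathcal F^n$ and $\mathcal F^{2n}=D_{-1}$. Composing the propagators for $\nu=n_ja_1\omega$ and $\nu=n_ja_2\omega$ gives Statement~1.

The conjugates of $\omega x_j$ and $\partial_j$ by $\U(t)$ are linear combinations of $\omega x_j$ and $\partial_j$, with uniformly bounded coefficients. This gives Statement~2.

Let $v(t)=\U(t)f$, $t\in[0,T_1]$ and $\nu_j:=n_ja_1\omega$, which is at most $1$ for large $R$. We have
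\[
\U(t)x_jf=\Big(\cos(\nu_jt)x_j+i\frac{\sin(\nu_jt)}{\nu_j}\partial_j\Big)v,\qquad
\U(t)\partial_jf=\big(i\nu_j\sin(\nu_jt)x_j+\cos(\nu_jt)\partial_j\big)v .
\]
For real $\rho,\rho'$, one has $|\rho'|\,\big|\partial_j|v|\big|\le|(\rho x_j+i\rho'\partial_j)v|$. Therefore
\[
\big\|\partial_j|v(t)|\big\|_2\le\frac{C\|f\|_\Sigma}{d_j(t)},\qquad d_j(t):=1+\frac{|\sin(\nu_jt)|}{\nu_j}.
\]
The Sobolev inequality $\|h\|_6\le C\prod_j\|\partial_jh\|_2^{1/3}$ gives $\|v(t)\|_6^4\le C\|f\|_\Sigma^4\prod_jd_j(t)^{-4/3}$.

Let $t_*:=\pi/(2\max_j\nu_j)$. On $[0,t_*]$, each $d_j$ is at least $\jb{t}/C$, so the integral of the product over $[\tau,t_*]$ is $O(\jb{\tau}^{-3})$. By \eqref{Q}, the functions $\sin(n_js)$ have no common zero in $(0,\pi/2]$. Thus, at each time in $[t_*,T_1]$, some $d_j$ is at least $1/(C\omega)$. On this interval, the product is bounded by $C\omega^{4/3}\sum_jd_j^{-4/3}$, and $\int_0^{T_1}d_j^{-4/3}\le C$. This proves Statement~3 on $[\tau,T_1]$. On $[T_1,T-\tau]$, we argue backward in time from $v(T)=\kappa D_{-\ell}f$.
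\end{proof}

\subsection{The nonlinear flow}

Fix $f\in\Sph$ and set $g:=\kappa D_{-\ell}f$. Let $\psi$ and $\widetilde\psi$ solve \eqref{NLS} on $[0,T]$, with the potentials $U$ and $\widetilde U$ respectively, and the same initial datum $\Omega_+f$.

\begin{proposition}\label{Prop:H1}
As $R\to\infty$, $\psi(T)$ and $\widetilde\psi(T)$ converge to $\Omega_-g$ in $H^1$, and $\psi,\widetilde\psi$ remain bounded in $Z([0,T])$.
\end{proposition}

\begin{proof}
We treat $\psi$; the proof for $\widetilde\psi$ is the same, with $r_R=0$. Let $\eta>0$ be small. The constants $C$ below depend neither on $\eta$ nor on $R$.

\medskip\noindent\emph{Step 1: Three approximate solutions.} Choose $f'\in\Sch$ with $\|f'-f\|_\Sigma\le\eta$, and let $v(t):=\U(t)f'$. By Proposition~\ref{Prop:scatt}, there are solutions $\phi_\pm$ of \eqref{NLS} without potential, with data in $\Sch$, such that
\begin{align*}
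\|\phi_+(0)-\Omega_+f\|_\Sigma+\|\Omega_+^{-1}\phi_+(0)-f\|_\Sigma&\le\eta,\\
\|\phi_-(0)-\Omega_-g\|_\Sigma+\|\Omega_-^{-1}\phi_-(0)-g\|_\Sigma&\le\eta .
\end{align*}
Next, fix $\tau\ge\eta^{-2/3}$ so large that
\[
\|\phi_+(\tau)-e^{i\tau\Delta/2}f\|_{H^1}+\|\phi_-(-\tau)-e^{-i\tau\Delta/2}g\|_{H^1}\le C\eta .
\]
As $R\to\infty$, Lemma~\ref{lem:cont} shows that $v(\tau)\to e^{i\tau\Delta/2}f'$ and $v(T-\tau)\to e^{-i\tau\Delta/2}\kappa D_{-\ell}f'$ in $\Sigma$. Since $\|h\|_w\le C\|h\|_{H^1}+\omega\|xh\|_2$ and $\omega\to0$, we obtain, for large $R$,
\begin{equation}\label{match}
\|\phi_+(\tau)-v(\tau)\|_w+\|\phi_-(-\tau)-v(T-\tau)\|_w\le C\eta .
\end{equation}
We use $\phi_+$ on $[0,\tau]$, then $v$ on $[\tau,T-\tau]$, and $\phi_-(\cdot-T)$ on $[T-\tau,T]$. By Proposition~\ref{Prop:scatt} and Lemmas~\ref{lem:stab} and~\ref{lem:harm}, for large $R$ each of these functions satisfies $\|\cdot\|_Z+\sup\|\cdot\|_w\le C$ on its interval.

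\medskip\noindent\emph{Step 2: The sources.} On the first and third intervals, the source is $-U\phi_\pm$. It tends to $0$ in $S'_w$, because $\tau$ is fixed, $\phi_\pm\in C^0(\R,\Sch)$ and $|U|+|\nabla U|\le C\omega^2\jb{x}^2$.

On the second interval, the source is $-a^2r_Rv-\lambda|v|^2v$. By \eqref{holder} and Lemma~\ref{lem:harm},
\[
\big\||v|^2v\big\|_{S'_w}\le C\|v\|_{Z([\tau,T-\tau])}^2\sup\|v\|_w\le C(\eta+\omega^{2/3}).
\]
By \eqref{lens} and Statement~2 of Lemma~\ref{lem:harm},
\[
\int_0^T\|r_Rv\|_w\,dt\le C_{f'}R^{\alpha-k-1}\omega^{-k-2}\le C'_{f'}R^{1-k\alpha/2},
\]
which tends to $0$ by \eqref{k}.

\medskip\noindent\emph{Step 3: Conclusion.} For $\eta$ small and $R$ large, we apply Statement~3 of Lemma~\ref{lem:stab} on the three intervals in turn, using \eqref{match} at the junctions. We get $\|\psi\|_{Z([0,T])}\le C$ and $\|\psi(T)-\phi_-(0)\|_w\le C\eta$. Thus $\limsup_{R\to\infty}\|\psi(T)-\Omega_-g\|_{H^1}\le C\eta$.
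\end{proof}

When $\alpha>1$, the force $\nabla V$ is unbounded, and we must also control the mass left far from the origin.

\begin{proposition}\label{Prop:X}
As $R\to\infty$, $\psi(T)\to\Omega_-g$ for the norm $\|\cdot\|_X$.
\end{proposition}

\begin{proof}
If $\alpha\le1$, this is Proposition~\ref{Prop:H1}. Assume $\alpha>1$, so that $k=3$ and $\beta=\alpha-1$. By Statement~1 of Lemma~\ref{lem:stab},
\begin{equation}\label{wbound}
\|\psi(t)\|_w+\|\widetilde\psi(t)\|_w\le C,\qquad t\in[0,T].
\end{equation}

\noindent\emph{Step 1: $\widetilde\psi(T)$ is bounded in $\Sigma$.} The operator $A_j(t):=\U(t)x_j\U(t)^{-1}$ commutes with $i\partial_t+\frac12\Delta-\widetilde U$. It has the form $\rho(t)x_j+i\rho'(t)\partial_j$ with real coefficients, so that
\[
A_j(|h|^2h)=2|h|^2A_jh-h^2\,\overline{A_jh}.
\]
Split $[0,T]$ into a bounded number of intervals on which $\|\widetilde\psi\|_Z$ is small. The Strichartz estimate \eqref{strich} and \eqref{holder} give $\|A_j\widetilde\psi\|_{L^\infty L^2}\le C\|x_j\Omega_+f\|_2$. As $A_j(T)=-x_j/\ell$, the claim follows. Since $\beta<1$, Proposition~\ref{Prop:H1} and interpolation yield $\|\widetilde\psi(T)-\Omega_-g\|_X\to0$.

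\medskip\noindent\emph{Step 2: A rate in $L^2$.} Let $N\ge1$ and $\chi:=\chi_0(\omega x/N)$, where $\chi_0\in C_c^\infty(\R^3,[0,1])$ equals $1$ on the unit ball. By \eqref{wbound}, $\|\mathbf 1_{|\omega x|\ge N}\widetilde\psi\|_{L^\infty L^2}\le C/N$. The function $\chi\widetilde\psi$ solves \eqref{NLS} with the potential $U$ and the source
\[
\nabla\chi\cdot\nabla\widetilde\psi+\tfrac12(\Delta\chi)\widetilde\psi+\lambda(\chi-\chi^3)|\widetilde\psi|^2\widetilde\psi-a^2r_R\chi\widetilde\psi .
\]
The first two terms are $O(T\omega/N)=O(1/N)$ in $L^1L^2$. The third one is $O(1/N)$ in $S'$, by \eqref{holder}. For the last one, \eqref{lens} and \eqref{wbound} give
\[
\|r_R\chi\widetilde\psi\|_{L^1L^2}\le CTR^{\alpha-4}(N/\omega)^3\|x\widetilde\psi\|_{L^\infty L^2}\le CR^{1-3\alpha/2}N^3 .
\]
We choose $N=R^{(3\alpha-2)/8}$, so that this is $O(1/N)$ too. By Statement~2 of Lemma~\ref{lem:stab}, the difference $h:=\psi(T)-\widetilde\psi(T)$ satisfies $\|h\|_2\le C/N$.

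\medskip\noindent\emph{Step 3: Conclusion.} By \eqref{wbound}, $\|xh\|_2\le C/\omega$. Hence
\[
\big\||x|^\beta h\big\|_2\le\|h\|_2^{2-\alpha}\|xh\|_2^{\alpha-1}\le CN^{\alpha-2}\omega^{1-\alpha}\le CR^{-(2-\alpha)^2/8}\longrightarrow0 .
\]
Together with Step~1 and Proposition~\ref{Prop:H1}, this proves the result.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:dil}]
The potentials $a_1^2U_R$ and $a_2^2U_R$ are realizable. If $\Omega_+f\in K$, we thus have $\psi(T)\in K$. By Proposition~\ref{Prop:X}, $\kappa\,\Omega_-D_{-\ell}f=\Omega_-g\in K$, and $K$ is invariant under constant phases.
\end{proof}

\section{Linear control at large scales}\label{sec:lin}

\subsection{The linear criterion}

The use of recurrence and of Lie brackets below is classical in geometric control \cite{Jur}. We give a direct proof because we need the topology of $\Sigma$, and because only nonnegative densities $m$ are available.

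\begin{proof}[Proof of Theorem~\ref{Thm:lin}]
Call an operator \emph{admissible} if it maps $\A$ into $\A$. Products of admissible operators are admissible, and so are strong limits on $\Sigma$.

\medskip\noindent\emph{Step 1: If $W=V_\infty*m$ with $0\le m\in C_c^\infty$, then $e^{-itH_W}$ is admissible for all $t\in\R$.} By Lemma~\ref{lem:jets}, there is $m_0\ge0$ such that $W_0:=V_\infty*m_0$ has Hessian $D^2Q$ at the origin. The functions $\rho^2W_0^\flat(\cdot/\rho)$, $\rho\ge1$, differ from $V_\infty*(\rho^{2-\alpha}m_0^\rho)$ by affine functions. They form a bounded family, which tends to $Q$ as $\rho\to\infty$. By Lemma~\ref{lem:cont}, $e^{-itH}$ is admissible for $t\ge0$, where $H:=H_{W+\eps Q}$ and $\eps>0$.

The operator $H$ has compact resolvent and form domain $\Sigma$. Expanding $f\in\Sigma$ in eigenfunctions, we see that $t\mapsto e^{-itH}f$ is almost periodic with values in $\Sigma$. So there are $t_n\to+\infty$ with $e^{-it_nH}f\to f$ in $\Sigma$. If $f\in\A$ and $t>0$, then $e^{itH}f=\lim e^{-i(t_n-t)H}f\in\A$. We let $\eps\to0$, using Lemma~\ref{lem:cont} again. In particular, $e^{it\Delta/2}$ is admissible for all $t\in\R$.

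\medskip\noindent\emph{Step 2: For $\xi\in\mathcal O$ and $t,\theta\in\R$, the multiplication by $e^{it\cos(\xi\cdot x+\theta)}$ is admissible.} Let $W$ be as in Step~1. The operators $e^{is(-\frac\eps2\Delta+W)}=e^{is\eps H_{W/\eps}}$ are admissible. By \eqref{apriori}, they are uniformly bounded on $\Sigma$ for $|s|\le1$ and $\eps\in(0,1]$. For $f\in\Sch$, Duhamel's formula gives
\[
\big\|e^{\pm i(-\frac\eps2\Delta+W)}f-e^{\pm iW}f\big\|_\Sigma\le C\eps\sup_{|s|\le1}\|\Delta(e^{isW}f)\|_\Sigma .
\]
Hence $e^{\pm iW}$ is admissible. Taking products, $e^{iV_\infty*m}$ is admissible for every real $m\in C_c^\infty$.

If $\varphi_n\to\varphi$ and $\nabla\varphi_n\to\nabla\varphi$ pointwise, with $|\nabla\varphi_n|\le C\jb{x}$, then $e^{i\varphi_n}\to e^{i\varphi}$ strongly on $\Sigma$, by dominated convergence. Since $|\nabla V_\infty|\le C|x|^{\alpha-1}$, the previous conclusion extends by density to every real $m\in\Sch$.

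Let $\zeta\in\Sch$ be real, with $\zeta(0)=1$ and $\widehat\zeta$ compactly supported, and let $\varphi_\eps(x):=t\,\zeta(\eps x)\cos(\xi\cdot x+\theta)$. For small $\eps$, the support of $\widehat\varphi_\eps$ is a compact subset of $\mathcal O\cup(-\mathcal O)$. By \eqref{O}, $\varphi_\eps=V_\infty*m$ for some real $m\in\Sch$. We let $\eps\to0$.

\medskip\noindent\emph{Step 3: Weyl operators.} Let $\g$ be the set of bounded skew-adjoint operators $A$ on $L^2$, which are also bounded on $\Sigma$, and such that $e^{tA}$ is admissible for all $t\in\R$. The Lie product and commutator formulas converge in the norm of $\mathcal L(\Sigma)$, so $\g$ is a real Lie algebra. Among bounded skew-adjoint operators, it is closed under strong convergence of sequences on $\Sigma$. By Step~1, it is invariant under conjugation by $e^{is\Delta/2}$.

For $z=(\xi,y)\in\R^6$, let $E_z:=e^{i\xi\cdot x+y\cdot\nabla}$. These unitary operators depend strongly continuously on $z$ in $\mathcal L(\Sigma)$, with norm $O(\jb{z})$. They satisfy $E_z^*=E_{-z}$ and
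\[
[E_z,E_{z'}]=2i\sin\Big(\frac{\sigma(z,z')}{2}\Big)E_{z+z'},\qquad \sigma(z,z'):=y\cdot\xi'-\xi\cdot y' .
\]
Let $\Lambda$ be the set of $z$ such that $E_z\in\g+i\g$, that is, $E_z-E_{-z}\in\g$ and $i(E_z+E_{-z})\in\g$. It is closed and symmetric. Since $e^{-is\Delta/2}E_{(\xi,0)}e^{is\Delta/2}=E_{(\xi,s\xi)}$, Step~2 shows that $\Lambda$ contains
\[
\Lambda_0:=\{(\xi,s\xi)\,;\ \xi\in\mathcal O,\ s\in\R\}.
\]
If $z\in\Lambda\setminus\{0\}$, then $(\xi,s)\mapsto\sigma(z,(\xi,s\xi))$ is a nonconstant polynomial. It avoids $2\pi\Z$ on a dense subset of $\mathcal O\times\R$. The commutator formula and the closedness of $\Lambda$ give $z\pm\Lambda_0\subset\Lambda$. This also holds for $z=0$. Therefore $\Lambda$ contains the additive group generated by $\Lambda_0$. This group contains a neighborhood of $0$ in $\R^3\times\{0\}$, and all the points $(0,s\xi)$ with $\xi\in\mathcal O$, $s\in\R$. Thus $\Lambda=\R^6$.

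\medskip\noindent\emph{Step 4: Conclusion.} An operator with kernel in $\Sch(\R^6)$ can be written $\int F(z)E_z\,dz$ with $F\in\Sch(\R^6)$ \cite[Chapter~1]{Fol}. If it is skew-adjoint, it is the strong limit on $\Sigma$ of the skew-adjoint parts of Riemann sums, so it belongs to $\g$. Since $\Sch$ is dense in $\Sigma$, every skew-adjoint operator of finite rank with range in $\Sigma$ belongs to $\g$. Given $f\in\A$ and $g\in\Sph$, there is such an operator $A$, with range in the span of $f$ and $g$, for which $e^Af=g$. Hence $g\in\A$.
\end{proof}

\subsection{Proof of Theorem~\ref{Thm:main}}

We apply Theorem~\ref{Thm:lin} to
\[
\A:=\{f\in\Sph\,;\ \Omega_-D_\ell f\in K\text{ for all }\ell>0\}.
\]
This set is closed in $\Sigma$, by the continuity of $\Omega_-$, and invariant under $D_\ell$ for $\ell>0$. Theorem~\ref{Thm:dil} reads
\begin{equation}\label{relay}
\Omega_+f\in K\quad\Longrightarrow\quad D_{-1}f\in\A .
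\end{equation}
Taking $f=\Omega_+^{-1}\psi_0$, we see that $\A$ is not empty.

Let $f\in\A$, $t\ge0$ and $W=V_\infty*m+L$, with $0\le m\in C_c^\infty$ and $L$ real affine. For large $\ell$, Proposition~\ref{Prop:real} shows that
\[
U^\ell:=\ell^{-2-\alpha}\,V*m^\ell+\ell^{-2}L(\cdot/\ell)
\]
is realizable. Moreover $\ell^2U^\ell(\ell\,\cdot)=W_\ell[m]+L$. By \eqref{scaling},
\[
K\ni\Phi^{\ell^2t}_{U^\ell,\lambda}\,\Omega_-D_\ell f=\Omega_+D_\ell f_\ell,\qquad
f_\ell:=\big(\Omega_+^{\lambda/\ell}\big)^{-1}\,\Phi^t_{W_\ell[m]+L,\,\lambda/\ell}\;\Omega_-^{\lambda/\ell}f .
\]
By \eqref{relay} and the invariance of $\A$ under dilations, $D_{-1}f_\ell\in\A$. As $\ell\to\infty$, Statement~3 of Proposition~\ref{Prop:scatt} and Lemmas~\ref{lem:cont} and~\ref{lem:blow} give $f_\ell\to e^{-itH_W}f$ in $\Sigma$. Therefore $D_{-1}e^{-itH_W}f\in\A$. The case $t=0$ shows that $D_{-1}\A\subset\A$, and then $e^{-itH_W}f\in\A$.

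Theorem~\ref{Thm:lin} yields $\A=\Sph$. Consequently $K\supset\Omega_-\Sph=\Sph$. Since the norm $\|\cdot\|_X$ dominates the $H^1$ norm, the theorem is proved. \qed

\section{Negative results}\label{sec:neg}

We now prove Theorem~\ref{Thm:neg}.

\subsection{Bounded times and quadratic traps}

As in \cite[Section~5.2]{BCP}, we follow a classical trajectory. Use \eqref{frame} with $\ddot q=-\nabla V(q)-u$. The potential \eqref{frameU} becomes $U(t,x)=V(x+q)-\nabla V(q)\cdot x$. It satisfies \eqref{H} with $\omega=b=1$ and constants independent of $u$. By Statement~1 of Lemma~\ref{lem:stab}, $\|\psi(t;u,\psi_0)\|_4=\|\Psi(t)\|_4$ is bounded on $[0,T]$, uniformly in $u$.

If $V$ is as in Statement~2, then $U-V$ depends only on $t$. The energy $\frac12e(\Psi)^2+\int V|\Psi|^2$ is then conserved, and the $L^4$ bound holds uniformly in $u$ and $t\ge0$.

By Fatou's lemma, the $L^2$ closure of a bounded subset of $L^4$ is bounded in $L^4$. No ball of $(\Sph,\|\cdot\|_2)$ is bounded in $L^4$. This proves Statements~1 and~2.

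\subsection{Short range traps}

We combine Cook's argument with an interaction Morawetz estimate. Let $\Gamma(x):=\pi^{-3/4}e^{-|x|^2/2}$ and $\phi(t):=e^{i(t+t_0)\Delta/2}\Gamma$, with $t_0\ge1$. We take $\psi_0=\phi(0)$ and use \eqref{frame} with $\ddot q=-u$, so that $U(t,x)=V(x+q(t))$. The constants below are independent of $u$ and $t_0$. By \eqref{apriori}, $\|\nabla\Psi(t)\|_2\le C(1+t)$.

Consider the interaction Morawetz functional
\[
\mathcal M(t):=\iint|\Psi(t,y)|^2\,\frac{x-y}{|x-y|}\cdot\IM\big(\overline\Psi\nabla\Psi\big)(t,x)\,dx\,dy,\qquad|\mathcal M(t)|\le\|\nabla\Psi(t)\|_2 .
\]
Without potential, $\mathcal M'\ge c\|\Psi\|_4^4$ for some $c>0$ \cite{CKSTT}. The potential only adds the force $-|\Psi|^2\nabla U$ to the momentum equation, so here $\mathcal M'\ge c\|\Psi\|_4^4-\|\nabla V\|_\infty$. We infer $\int_0^t\|\Psi\|_4^4\le C(1+t)$, and then
\begin{equation}\label{moraw}
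\int_0^t\|\Psi(s)\|_4^2\,ds\le C(1+t).
\end{equation}
Let $1/r=1/2-1/p$. Using $\|\Psi\|_3^3\le\|\Psi\|_4^2$ and the decay of the free Gaussian,
\[
\Big|\frac{d}{dt}\langle\Psi,\phi\rangle\Big|\le\|V\|_p\|\phi\|_r+\lambda\|\Psi\|_3^3\|\phi\|_\infty
\le C(t+t_0)^{-3/p}+C(t+t_0)^{-3/2}\|\Psi\|_4^2 .
\]
By \eqref{moraw} and an integration by parts, the integral of the right hand side over $(0,\infty)$ is at most $C(t_0^{1-3/p}+t_0^{-1/2})$. Since $p<3$, for large $t_0$ we have $|\langle\Psi(t),\phi(t)\rangle|\ge1/2$ for all $t\ge0$ and all controls.

Suppose that $\|\psi(t;u,\psi_0)-e^{i\theta}\Gamma\|_2\le1/4$. Then $\Psi(t)$ is within distance $1/4$ of a function whose modulus is a translate of $\Gamma$. Hence
\[
\tfrac12\le|\langle\Psi(t),\phi(t)\rangle|\le\tfrac14+\|\Gamma\|_1\|\phi(t)\|_\infty\le\tfrac14+Ct_0^{-3/2},
\]
which is false for large $t_0$. This proves Statement~3. \qed

\appendix
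\section{Appendix}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:stab}]
Since $|\nabla w|\le\omega$ and $|\nabla U|\le M\omega w$, Statement~1 follows from \eqref{apriori} and Gr\"onwall's lemma.

\medskip\noindent\emph{Step 1: Uniform Strichartz estimates.} For an at most quadratic potential, the linear propagator from time $s$ to time $t$ maps $L^1$ to $L^\infty$ with norm at most $C|t-s|^{-3/2}$, provided that $|t-s|\le t_1$. The constants $C$ and $t_1>0$ depend only on the bounds for the derivatives of order at least two \cite{Fuj1,Fuj2}. In the variables $(\omega t,\sqrt\omega\,x)$, the interval $I$ has length at most $M$, and these derivatives are bounded by $M_\gamma\omega^{|\gamma|/2-1}\le M_\gamma$. The Strichartz estimates of \cite{KT} are invariant under this scaling. Therefore, on every subinterval $I'\subset I$ and for every $s\in I'$,
\begin{equation}\label{strich}
\|h\|_{S(I')}\le C\|h(s)\|_2+C\big\|(i\partial_t+\tfrac12\Delta-U)h\big\|_{S'(I')} .
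\end{equation}

\noindent\emph{Step 2: Statement 2.} Let $h:=\psi-\phi$ and $F:=|\psi|^2\psi-|\phi|^2\phi$. We have $|F|\le C(|\psi|^2+|\phi|^2)|h|$. Split $I$ into a number of intervals controlled by $M$, on each of which $\|\psi\|_Z+\|\phi\|_Z$ is small. By \eqref{holder}, the nonlinear term is absorbed in \eqref{strich} on each interval. Iterating gives the result.

\medskip\noindent\emph{Step 3: Statement 3.} Let $Y$ be one of the operators $\partial_1,\partial_2,\partial_3,w$. By \eqref{H} and $|\Delta w|\le C\omega^2$,
\[
\big|[Y,\tfrac12\Delta-U]h\big|\le C\omega\big(|\nabla h|+w|h|\big),\qquad
|YF|\le C(|\phi|+|h|)^2|Yh|+C(|\phi|+|h|)\,|h|\,|Y\phi| .
\]
As $\psi,\phi\in C^0(I,\Sigma)$, \eqref{strich} shows that $\|h\|_{S_w}$ is finite. By \eqref{holder}, $\|h\|_Z\le C\|h\|_{S_w}$. Let $I'$ be a subinterval with endpoint $s$, and let $z:=\|\phi\|_{Z(I')}+\|h\|_{Z(I')}$. Then \eqref{strich}, \eqref{holder} and $\sup\|\phi\|_w\le M$ give
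\[
\|h\|_{S_w(I')}\le C\big(\|h(s)\|_w+\delta\big)+C\big(\omega|I'|+z+z^2\big)\|h\|_{S_w(I')} .
\]
Split $I$, on each side of $t_0$, into a number of intervals controlled by $M$, on which $\omega|I'|+\|\phi\|_{Z(I')}\le c$, with $c$ small. As long as $\|h\|_{Z(I')}\le c$, the last term is absorbed, and
\[
\|h\|_{Z(I')}+\|h\|_{S_w(I')}\le C\big(\|h(s)\|_w+\delta\big).
\]
If $\delta_0$ is small enough, a continuity argument shows that this bound holds on each of the successive intervals. Summing gives the result.
\end{proof}

\end{document}
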